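# Graph products and the Borel complexity of measure equivalence and quasi-isometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that measure equivalence and orbit equivalence of finitely generated groups are complete analytic equivalence relations. In particular, they are not Borel. The proof uses the idea of Escalier and Horbez that a measure equivalence between graph products recognizes the vertex groups through the maximal product subgroups. A related construction shows that quasi-isometry of finitely generated groups is a complete $K_\sigma$ equivalence relation, as conjectured by Thomas.

## 1. Introduction

Let $\mathcal G_n$ be the compact space of $n$-generated marked groups, and let $\mathcal G=\bigcup_n\mathcal G_n$. An equivalence relation $E$ is *Borel reducible* to $E'$ if there is a Borel map $f$ with $xEy\iff f(x)E'f(y)$. An equivalence relation is *complete analytic* if it is analytic and every analytic equivalence relation is Borel reducible to it. *Complete $K_\sigma$* relations are defined in the same way. We write $\mathbb N=\{1,2,\dots\}$.

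### Previous results

Thomas and Velickovic [TV] proved that isomorphism on $\mathcal G$ is a universal countable Borel equivalence relation. The complexity of Gromov's two coarser relations was not determined.

For **measure equivalence**, Ioana and Tucker-Drob [IT] answered a question of Thomas by proving that the relation is not smooth. They showed that every countable Borel equivalence relation reduces to it, even when it is restricted to torsion-free groups with property (T). To my knowledge this was the best lower bound, and it left open whether measure equivalence is Borel.

For **quasi-isometry**, Thomas [T1] proved that the relation is $K_\sigma$ and not smooth; see also [MOW]. He proved that quasi-isometry of connected $4$-regular graphs is complete $K_\sigma$, and conjectured the same for groups [T1, T2].

### New results

**Theorem A.** *There is an integer $n_0$ with the following property. For every analytic equivalence relation $E$ on $2^{\mathbb N}$ there is a continuous map $x\mapsto G_x$ from $2^{\mathbb N}$ to $\mathcal G_{n_0}$, with torsion-free values, such that*
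$$xEy\iff G_x,G_y\text{ are orbit equivalent}\iff G_x,G_y\text{ are measure equivalent}.$$
*Measure equivalence and orbit equivalence on $\mathcal G$ are complete analytic equivalence relations.*

Taking $E$ with a non-Borel class gives a finitely generated group whose measure equivalence class is not Borel. Orbits of Borel actions of Polish groups are Borel. Hence measure equivalence does not reduce to any such orbit relation, and in particular cannot be classified by countable structures.

**Theorem B.** *There is a continuous map $x\mapsto H_x$ from $\prod_{j\ge1}\{1,\dots,j\}$ to $\mathcal G_4$, with torsion-free values, such that*
$$\sup_j|x_j-y_j|<\infty\iff H_x,H_y\text{ are bi-Lipschitz equivalent}\iff H_x,H_y\text{ are quasi-isometric}.$$

Rosendal [R] proved that the relation on the left is complete $K_\sigma$. So Theorem B proves Thomas's conjecture.

All our groups surject onto a free group of rank two. We make no claim about the restriction of these relations to groups with property (T).

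### Method and credit

Escalier and Horbez [EH], following a strategy of Kida [K], recover the vertex groups of a graph product from a measure equivalence coupling. They first recognize the maximal product subgroups, and then pass to their factors. This yields an equivariant family of maps between graphs attached to the two groups.

In Section 3 we carry this out for infinite graphs, with the graph product extended by a group of graph automorphisms. Choosing vertex groups with property (T) makes the argument short. Finite generation requires only finitely many orbits of *vertices*, so infinitely many orbits of *edges* remain available for coding.

Sections 4 and 5 use this freedom to turn measure equivalence into the solvability of linear equations in identically distributed random variables. Section 6 shows that this solvability problem is universal. It uses the fact that non-integrable variables with prescribed laws can have different constant sums; see Simons [S] and [PRWW] for this phenomenon. The finite approximations in that section are in the spirit of Louveau and Rosendal [LR].

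Section 7 proves Theorem B with groups of the same form, and can be read directly after Section 2. It uses shears along a central direction, as in Gersten [Ge] and Frigerio–Sisto [FS]. It also uses Bowditch's invariant [B], which was studied for semidirect products of this kind in [KLS].

## 2. Preliminaries

### Couplings

A *coupling* of countable groups $G$ and $H$ is a nonzero standard $\sigma$-finite measure space $(\Omega,m)$ with a measure-preserving action of $G\times H$, such that each factor acts freely with a fundamental domain of finite measure. The groups are *measure equivalent* if a coupling exists. They are *orbit equivalent* if some coupling has a common fundamental domain. This is equivalent to having free probability measure-preserving (p.m.p.) actions with the same orbits; see [EH, §3.1].

If $X$ is a fundamental domain for $H$, define $\omega(g,x)\in H$ by
$$g\cdot x:=(g,\omega(g,x))x\in X\qquad(g\in G,\ x\in X).$$
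This gives a measure-preserving action of $G$ on $X$, and $\omega$ is a cocycle. We discard invariant null sets when convenient.

### Graph products

Let $\Gamma$ be a countable simple graph with a group $T_v$ at each vertex. The *graph product* $N$ is the free product of the $T_v$ modulo the relations $[T_u,T_v]=1$ for adjacent $u,v$.

For a set $S$ of vertices, let $N_S=\langle T_v:v\in S\rangle$. Killing the other vertex groups shows that $N_S$ is a retract of $N$ and is the graph product over the induced subgraph on $S$. The following facts therefore pass from finite to countable graphs.

**(F1)** A graph product of torsion-free groups is torsion-free [Gr, Corollary 3.28].

**(F2)** If $S,S'$ are finite and $g\in N$, then $gN_Sg^{-1}\cap N_{S'}=hN_Uh^{-1}$ for some $U\subseteq S\cap S'$ and $h\in N_{S'}$ [AM, Proposition 3.4].

For $1\le i\le5$, let $T^{(i)}$ be the principal congruence subgroup of level $3$ in $\mathrm{SL}_{i+2}(\mathbb Z)$. These groups are infinite, finitely generated and torsion-free, and have property (T). They are pairwise not measure equivalent, by the following result of Zimmer [Z]; see also [F].

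**(F3)** For $m,n\ge3$, lattices in $\mathrm{SL}_m(\mathbb R)$ and $\mathrm{SL}_n(\mathbb R)$ are measure equivalent only if $m=n$.

Call a countable graph *admissible* if its vertices are colored by $\{1,\dots,5\}$, it has no triangles, and every vertex has at least two neighbors. Let $N(\Gamma)$ be its graph product, with a copy of $T^{(i)}$ at each vertex of color $i$.

A *vertex subgroup* is a conjugate of some $T_v$. Its *type* $v$ is determined by its image in $\bigoplus_vT_v$. An *edge subgroup* is a conjugate $g(T_u\times T_v)g^{-1}$ with $u,v$ adjacent. Its *factors* are $gT_ug^{-1}$ and $gT_vg^{-1}$.

**Lemma 2.1.** *Let $\Gamma$ be admissible.*

1. *Distinct vertex subgroups intersect trivially.*
2. *Distinct edge subgroups intersect trivially or in a common factor.*
3. *The only vertex subgroups contained in an edge subgroup are its two factors.*
4. *Every factor of an edge subgroup $A$ equals $A\cap A'$ for some edge subgroup $A'\ne A$.*

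*Proof.* Let each of $S,S'$ be a vertex or an edge. For $U\subseteq S'$, the subgroup $N_U$ is normal in $N_{S'}$. So (F2) gives $gN_Sg^{-1}\cap N_{S'}=N_U$ with $U\subseteq S\cap S'$. This proves (3).

If $U=S=S'$, then $N_S\le gN_Sg^{-1}$. The retraction onto $N_S$ is injective on the larger group and surjective on the smaller, so the two are equal. This proves (1) and (2). For (4), use a second neighbor of the relevant vertex. ∎

Suppose a group $\Pi$ acts on $\Gamma$ preserving colors. It then acts on $N(\Gamma)$ by permuting the copies of the $T^{(i)}$. The group $N(\Gamma)\rtimes\Pi$ permutes the vertex subgroups and the edge subgroups by conjugation. It acts on $\Gamma$ through $\Pi$, and the type map is equivariant.

## 3. Recognizing the vertex groups

Call a countable group *poly-free* if it has a finite subnormal series with free quotients.

**Theorem 3.1.** *Let a poly-free group $\Pi$ act on admissible graphs $\Gamma,\Gamma'$, preserving colors. Let $\Omega$ be a coupling of $G=N(\Gamma)\rtimes\Pi$ and $H=N(\Gamma')\rtimes\Pi$. There is a measurable family of color-preserving graph homomorphisms $\theta_x:\Gamma\to\Gamma'$, for $x\in\Omega$, such that*
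$$\theta_{(p,h)x}(pv)=h\,\theta_x(v)\qquad(p\in\Pi,\ h\in H,\ v\in\Gamma).\tag{3.1}$$

The first lemma is due to Adams and Spatzier [AS]. We include a proof because we do not assume ergodicity.

**Lemma 3.2.** *Let $A\curvearrowright(X,\mu)$ be a p.m.p. action of a countable group with property (T). Let $L$ be a countable group acting without inversions on a countable tree, and let $\omega:A\times X\to L$ be a cocycle. There is a measurable map $f$ from $X$ to the vertices of the tree with $f(ax)=\omega(a,x)f(x)$.*

*Proof.* For $t>0$, the kernel $e^{-td(v,w)}$ on a tree is positive definite. So there is a unitary representation of $L$ on a Hilbert space $\mathcal H_t$ densely spanned by vectors $\delta_v$, with $\ell\delta_v=\delta_{\ell v}$ and $\langle\delta_v,\delta_w\rangle=e^{-td(v,w)}$.

Let $A$ act on $L^2(X;\mathcal H_t)$ by $(a\xi)(ax)=\omega(a,x)\xi(x)$. Fix a vertex $o$. The constant function $\delta_o$ satisfies
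$$\langle a\delta_o,\delta_o\rangle=\int e^{-td(\omega(a,x)o,o)}\,d\mu(x)\longrightarrow1\qquad(t\to0).$$
By property (T), for small $t$ there is a nonzero invariant vector $\xi$.

When $\xi(x)\ne0$, the function $v\mapsto|\langle\xi(x),\delta_v\rangle|$ is nonzero. It tends to $0$ as $d(o,v)\to\infty$, since $\xi(x)$ is a limit of finite combinations of the $\delta_w$. The vertices where it exceeds half its supremum thus form a nonempty bounded set.

The center of this set is a vertex or the midpoint of an edge. In the second case, choose an endpoint using an invariant orientation. This defines an equivariant $f$ on an invariant set of positive measure. Exhaustion finishes the proof. ∎

**Lemma 3.3.** *Let $A\curvearrowright X$ be as in Lemma 3.2, let $H$ be as in Theorem 3.1, and let $\omega:A\times X\to H$ be a cocycle. There are a countable measurable partition $X=\bigsqcup W_i$ and edge subgroups $B_i\le H$ such that $\omega(a,x)\in B_i$ whenever $x,ax\in W_i$.*

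*Proof.* Suppose that, on an invariant set, the cocycle takes values in a subgroup $L$ acting without inversions on a countable tree. Partition that set according to the $L$-orbit of $f(x)$, with $f$ from Lemma 3.2. The pieces are invariant. On each of them, the cocycle is cohomologous to one with values in the stabilizer of any chosen vertex of the orbit.

Put $N=N(\Gamma')$, and apply this reduction in three stages.

First, lift a subnormal series of $\Pi$ to $H$. Each term acts on a Cayley tree of its free quotient, with the next term as vertex stabilizer. After finitely many steps, the values lie in $N$.

Second, exhaust the vertices of $\Gamma'$ by finite sets $S_1\subseteq S_2\subseteq\cdots$. The group $N$ acts on the tree with vertex set $\bigsqcup_kN/N_{S_k}$ and edges joining $gN_{S_k}$ to $gN_{S_{k+1}}$. So on each piece we may assume that the values lie in $N_S$ for some finite $S$.

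Third, suppose some $v\in S$ is not adjacent to all other vertices of $S$. Let $U$ be its set of neighbors in $S$. Then
$$N_S=N_{S\setminus\{v\}}*_{N_U}N_{U\cup\{v\}},$$
and the Bass–Serre tree lets us replace $S$ by a proper subset. After finitely many steps $S$ is a clique. By admissibility, it is then contained in an edge.

On each of countably many invariant pieces, we now have a measurable map $k$ to $H$ such that $k(ax)\omega(a,x)k(x)^{-1}$ lies in a fixed edge subgroup. Subdivide so that $k$ is constant. ∎

*Proof of Theorem 3.1.* For measurable $W\subseteq\Omega$, put
$$\operatorname{Ret}(W)=\{(g,h)\in G\times H:m((g,h)W\cap W)>0\}.$$
We consider only trivial, vertex and edge subgroups of $G$ and $H$. These families are countable, and closed under finite intersections by Lemma 2.1.

For $A\le G$ and $B\le H$, say that $W$ *witnesses* $A\prec B$ if
$$(g,h)\in\operatorname{Ret}(W)\text{ and }g\in A\quad\Longrightarrow\quad h\in B.$$
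Measurable subsets of witnesses are witnesses. Write $A\prec_xB$ if $x$ lies in the essential union of all witnesses. Up to a null set, this is a countable union of witnesses. Define $B\prec_xA$ symmetrically, and write $A\approx_xB$ if both hold.

Off one invariant null set, the following statements and their symmetric versions hold.

**(i)** *If $A\prec_xB$, then $gAg^{-1}\prec_{(g,h)x}hBh^{-1}$.* Translating $W$ conjugates $\operatorname{Ret}(W)$.

**(ii)** *If $A\prec_xB$ and $A'\prec_xB'$, then $A\cap A'\prec_xB\cap B'$.* Intersect the witnesses.

**(iii)** *$\{1_G\}\prec_x\{1_H\}$.* Every fundamental domain for $H$ is a witness.

**(iv)** *If $A\prec_xB\prec_xA'$, then $A\cap A'$ has finite index in $A$.*

Suppose a set $W$ of positive measure witnesses both relations, and the index is infinite. The image $\overline W$ of $W$ in the finite measure space $H\backslash\Omega$ has positive measure. Its translates by representatives of $A/(A\cap A')$ cannot be essentially disjoint. So some $a\in A\setminus A'$ has $a\overline W\cap\overline W$ non-null. Then $(a,h)\in\operatorname{Ret}(W)$ for some $h$. This forces $h\in B$, and hence $a\in A'$, a contradiction.

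**(v)** *If $A\approx_xB$, then $A$ and $B$ are measure equivalent.*

Let $W$ have positive measure and witness both relations. Put $\Sigma=(A\times B)W$. If $(1,h)\Sigma\cap\Sigma$ is non-null, then $h\in B$. So a fundamental domain for $B$ on $\Sigma$ has essentially disjoint $H$-translates, and therefore has finite measure. The same argument applies to $A$. Thus $\Sigma$ is a coupling of $A$ and $B$.

**(vi)** *For every edge subgroup $A\le G$, there is an edge subgroup $B\le H$ with $A\prec_xB$.*

The group $A$ has property (T). Apply Lemma 3.3 to the coupling cocycle restricted to $A$. The sets $W_i$ witness $A\prec B_i$ and cover a fundamental domain for $H$. Now use (i).

We first recognize the edge subgroups. Fix $x$ and an edge subgroup $A$. By (vi), there are edge subgroups with $A\prec_xB\prec_xA'$. By (iv) and Lemma 2.1(2), $A=A'$, so $A\approx_xB$. The same argument gives uniqueness on both sides. Hence $\approx_x$ is a bijection between the edge subgroups of $G$ and those of $H$.

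We now pass to factors. Let $C$ be a vertex subgroup of $G$ and $A$ any edge subgroup containing it. Write $C=A\cap A'$ as in Lemma 2.1(4). Let $B\ne B'$ correspond to $A,A'$, and put $D=B\cap B'$. By (ii), $C\approx_xD$.

If $D$ were trivial, (iii) and (iv) would make $C$ finite. So $D$ is a factor of $B$. By (iv) and Lemma 2.1(1), $D$ is the unique vertex subgroup with $C\approx_xD$, and distinct $C$ give distinct $D$. Write $D=\Theta_x(C)$. In particular, $\Theta_x$ sends the two factors of $A$ to the two factors of $B$.

Let $\theta_x(v)$ be the type of $\Theta_x(T_v)$. This is measurable in $x$ and sends adjacent vertices to adjacent vertices. It preserves colors by (v) and (F3). Finally, (3.1) follows from (i) and $pT_vp^{-1}=T_{pv}$. ∎

## 4. Encoding a set of tuples in a group

Let $P$ be a finitely generated poly-free group acting on a nonempty countable set $V$ with finitely many orbits. A *system* is a $P$-invariant set $\mathcal R$ of finite tuples from $V$, all of length at least two.

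A *homomorphism* $\mathcal R\to\mathcal R'$ is a map $V\to V$ sending tuples of $\mathcal R$ to tuples of $\mathcal R'$. An *isomorphism* is a bijection of $V$ carrying $\mathcal R$ onto $\mathcal R'$. We give the set of systems the product topology.

Let $F$ be the free group with basis $V$. Regard tuples as positive words in $F$. The group $\Pi=F\rtimes P$ is finitely generated and poly-free.

Define a graph $\Gamma(\mathcal R)$ whose five color classes are $V$, $F\times V$, and three copies $F^0,F^1,F^2$ of $F$. For $q\in F$, $v\in V$ and $r\in\mathcal R$, join

- $q^2$ to $q^0$ and $q^1$;
- $(q,v)$ to $v$, $q^0$ and $(qv)^1$;
- $q^0$ to $(qr)^1$.

Superscripts here only indicate the copy of $F$.

Every vertex has at least two neighbors. A triangle would require a tuple in $\mathcal R$ of length zero or one. So $\Gamma(\mathcal R)$ is admissible.

Let $F$ act by left multiplication on all $F$-coordinates and trivially on all $V$-coordinates. Let $P$ act on all coordinates through its action on $V$. This defines a color-preserving action of $\Pi$ on the graph, with finitely many orbits of vertices. Put
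$$G(\mathcal R)=N(\Gamma(\mathcal R))\rtimes\Pi.$$

This group is torsion-free by (F1). It is generated by $\Pi$ and one vertex group from each orbit. We thus obtain a finite marking independent of $\mathcal R$.

The map $\mathcal R\mapsto G(\mathcal R)$ is continuous. Indeed, a word in the generators can be rewritten, independently of $\mathcal R$, as a word in finitely many vertex groups followed by an element of $\Pi$. Its triviality therefore depends on only a finite induced subgraph.

**Proposition 4.1.** *Let $\mathcal R,\mathcal R'$ be systems.*

1. *Suppose $P\curvearrowright X$ is p.m.p. and there is a measurable family of isomorphisms $\theta_x:\mathcal R\to\mathcal R'$ with $\theta_{px}(pv)=p\theta_x(v)$. Then $G(\mathcal R)$ and $G(\mathcal R')$ are orbit equivalent.*
2. *Every coupling $\Omega$ of $G(\mathcal R)$ and $G(\mathcal R')$ carries a measurable family of homomorphisms $\theta_x:\mathcal R\to\mathcal R'$ with*
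$$\theta_{(p,h)x}(pv)=h\theta_x(v)\qquad(p\in P,\ h\in G(\mathcal R')).$$
*Here $h$ acts on $V$ through its image in $P$.*

*Proof.* (1) Write $G(\mathcal R)=\Lambda\rtimes P$, where $\Lambda=N(\Gamma(\mathcal R))\rtimes F$, and define $\Lambda'$ likewise. An isomorphism $\theta$ of systems induces an automorphism of $F$ and a compatible isomorphism of graphs. It therefore induces an isomorphism $\widehat\theta:\Lambda\to\Lambda'$. This construction respects composition, so
$$\widehat\theta_{px}(p\lambda p^{-1})=p\,\widehat\theta_x(\lambda)\,p^{-1}.$$
It follows that
$$(\lambda p,h)(x,y)=\bigl(px,\ \widehat\theta_{px}(\lambda)\,p\,y\,h^{-1}\bigr)$$
defines an action of $G(\mathcal R)\times G(\mathcal R')$ on $X\times G(\mathcal R')$. It preserves the product of the given measure with counting measure.

The set $X\times\{1\}$ is a fundamental domain for the second factor. It is also one for the first, because $(x,\lambda'p)$ is obtained in exactly one way, by applying $\widehat\theta_x^{-1}(\lambda')p$ to $(p^{-1}x,1)$.

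(2) By Theorem 3.1, it suffices to show that every color-preserving graph homomorphism $\theta:\Gamma(\mathcal R)\to\Gamma(\mathcal R')$ restricts on $V$ to a homomorphism of systems.

The edges at $F^2$ show that $\theta$ acts on all three copies of $F$ by the same map $\psi$. The edges at $F\times V$ give $\psi(qv)=\psi(q)\theta(v)$. Let $r=v_1\cdots v_n\in\mathcal R$. The edge from $1^0$ to $r^1$ maps to an edge from $\psi(1)^0$ to $(\psi(1)\theta(v_1)\cdots\theta(v_n))^1$. Hence $\theta(v_1)\cdots\theta(v_n)\in\mathcal R'$. ∎

## 5. Equations in identically distributed variables

Let $J$ be countable. For each $j\in J$, fix rational weights $w_{j,1},\dots,w_{j,n_j}$ satisfying
$$n_j\ge5,\qquad w_{j,1}=1,\qquad\sum_lw_{j,l}=0.\tag{5.1}$$
Call $d\in\mathbb Z^J$ *solvable* if there is one probability measure $\nu$ on $\mathbb Z$ with the following property. For every $j$, there are jointly defined random variables $\xi_{j,1},\dots,\xi_{j,n_j}$, each of law $\nu$, such that
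$$\sum_lw_{j,l}\,\xi_{j,l}=d_j\quad\text{almost surely}.\tag{5.2}$$
No independence or integrability is assumed.

**Proposition 5.1.** *There is a continuous map $c\mapsto G(c)$ from $\mathbb Z^J$ to $\mathcal G_{n_0}$, with torsion-free values and with $n_0$ an absolute constant, such that the following are equivalent.*

1. *$c'-c$ is solvable.*
2. *$G(c)$ and $G(c')$ are orbit equivalent.*
3. *$G(c)$ and $G(c')$ are measure equivalent.*

*Proof.* Let $K$ be the free group on $a,b$. Choose elements $k_{j,l}$, for $j\in J$ and $1\le l\le n_j$, that freely generate a subgroup $L\le K$. Put
$$P=K\times\mathbb Z,\qquad V=(K\sqcup\{\infty\})\times\mathbb Z.$$
Let $P$ act by $(k,m)(g,t)=(kg,t+m)$, where $k\infty=\infty$. There are two orbits.

Let $\mathcal R_c$ consist of the following tuples, where all second coordinates range over $\mathbb Z$:

- **(R1)** $((g,t),(g,t+1))$, for $g\in K\sqcup\{\infty\}$;
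- **(R2)** $((g,t_1),(ga,t_2),(gb,t_3),(\infty,t_4))$, for $g\in K$;
- **(R3)** $((gk_{j,1},t_1),\dots,(gk_{j,n_j},t_{n_j}))$, for $g\in K$ and $j\in J$, subject to $\sum_lw_{j,l}t_l=c_j$.

By (5.1), this set is $P$-invariant, the three kinds of tuples are distinguished by length, and a tuple of kind (R3) exists for every $g$ and $j$. Such a tuple determines $k_{j,1}^{-1}k_{j,2}$, and hence $j$. In particular, $c\mapsto\mathcal R_c$ is continuous. Put $G(c)=G(\mathcal R_c)$ and $d=c'-c$.

Let $\theta:\mathcal R_c\to\mathcal R_{c'}$ be a homomorphism. By (R1), it has the form
$$\theta(g,t)=(\sigma(g),t+\varphi(g)).$$
By (R2), $\sigma$ fixes $\infty$, preserves $K$, and commutes with right multiplication by $a$ and $b$. So $\sigma$ is left multiplication by an element of $K$. Thus $\theta$ preserves the index $j$ of tuples of kind (R3), and
$$\sum_lw_{j,l}\,\varphi(gk_{j,l})=d_j\qquad(g\in K,\ j\in J).\tag{5.3}$$
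Conversely, if an integer-valued $\varphi$ satisfies (5.3), then $\theta_\varphi(g,t)=(g,t+\varphi(g))$ is an isomorphism.

**(3) implies (1).** Take the family $\theta_x$ from Proposition 4.1(2), with associated functions $\varphi_x$. If $k\in K$ and the image of $h$ in $P$ has second coordinate $m$, equivariance gives
$$\varphi_{(k,h)x}(kg)=\varphi_x(g)+m\qquad(g\in K\sqcup\{\infty\}).$$
So $\xi_g(x)=\varphi_x(g)-\varphi_x(\infty)$ satisfies $\xi_{kg}((k,h)x)=\xi_g(x)$.

Restrict these functions to a fundamental domain for $G(c')$ and normalize its measure. The induced action of $K$ preserves this measure, and $\xi_k(k\cdot x)=\xi_1(x)$. Hence all $\xi_k$, for $k\in K$, have the same law. Since the weights sum to zero, (5.3) shows that the variables $\xi_{k_{j,l}}$ satisfy (5.2).

**(1) implies (2).** Realize all the variables $\xi_{j,l}$ on $[0,1]$ with Lebesgue measure, and fix $f:[0,1]\to\mathbb Z$ of law $\nu$. By matching level sets, choose measure-preserving automorphisms $S_{j,l}$ with $\xi_{j,l}=f\circ S_{j,l}$.

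Let the free group $L$ act on $[0,1]$ with $k_{j,l}^{-1}$ acting as $S_{j,l}$. For uniformly random $y$, the function $g\mapsto f(g^{-1}y)$ on $L$ has a law invariant under left translation. It satisfies (5.3) almost surely for all $g\in L$.

Put independent copies of this function on the left cosets of $L$ in $K$, and set $\varphi(\infty)=0$. The resulting random function $\varphi$ has a $K$-invariant law. It satisfies (5.3), because each equation involves only one coset.

Let $X$ be the space of these functions with this law. Let $K$ act by $(k\varphi)(g)=\varphi(k^{-1}g)$, and let $\mathbb Z$ act trivially. Then $\theta_{p\varphi}(pv)=p\theta_\varphi(v)$ for $p\in P$, so Proposition 4.1(1) applies.

Finally, (2) implies (3) by definition. ∎

## 6. Proof of Theorem A

For $r\ge0$, an *$r$-block for $\nu$* is a random variable
$$Z=\sum_{l=1}^{2^{r+1}}\xi_l-\sum_{l=1}^{2^{r+1}}\xi'_l,$$
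where each of the $2^{r+2}$ variables has law $\nu$ and the joint law is arbitrary. The next lemma lets the single measure $\nu$ play the role of an arbitrary sequence of bounds.

**Lemma 6.1.**

1. *For every sequence $(\beta_r)_{r\ge0}$ of positive integers, there is a probability measure $\nu$ on $\mathbb Z$ such that, for all $r$ and all integers $e$ with $|e|\le\beta_r$, some $r$-block for $\nu$ equals $e$ almost surely.*
2. *For every probability measure $\nu$ on $\mathbb Z$, there are positive integers $\beta_r$ such that every $r$-block $Z$ for $\nu$ satisfies $\Pr(|Z|>\beta_r)\le2^{-r-2}$.*

*Proof.* (1) Let $C_r(\nu)$ be the set of constants that occur as $r$-blocks for $\nu$. It is symmetric and contains $0$. Adding the same independent variable to all $2^{r+2}$ variables shows that
$$C_r(\nu)\subseteq C_r(\nu*\nu')\tag{6.1}$$
for every probability measure $\nu'$ on $\mathbb Z$.

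Let $M$ equal $2^k-1$ with probability $2^{-k}$, for $k\ge1$. Let $\varepsilon$ be independent of $M$ and uniform on $\{0,1\}$. The variables $\varepsilon M$, $(1-\varepsilon)M$ and $(M-1)/2$ have the same law $\eta$, given by $\eta(\{2^k-1\})=2^{-k-1}$ for $k\ge0$. Also,
$$\varepsilon M+(1-\varepsilon)M-\frac{M-1}{2}-\frac{M-1}{2}=1.$$
So $e\in C_0(\eta_e)$, where $\eta_e$ is the image of $\eta$ under multiplication by $e$. Put $\nu_r=\eta_1*\cdots*\eta_{\beta_r}$. By (6.1), $C_0(\nu_r)$ contains every integer in $[-\beta_r,\beta_r]$.

Next put
$$\nu'_r=(1-2^{-r})\delta_0+2^{-r}\nu_r.$$
Divide the variables of an $r$-block into $2^r$ groups, each with two positive and two negative terms. Choose one group uniformly at random. Fill it with the variables of an independent constant $0$-block for $\nu_r$, and set all other variables to zero. Every variable then has law $\nu'_r$. Hence $C_0(\nu_r)\subseteq C_r(\nu'_r)$.

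Finally, take independent variables with laws $\nu'_0,\nu'_1,\dots$. By Borel–Cantelli, almost surely only finitely many are nonzero. Let $\nu$ be the law of their sum. By (6.1), it has the required property.

(2) Choose $q_r\in\mathbb N$ with $\nu(\{t:|t|>q_r\})\le4^{-r-2}$. Put $\beta_r=2^{r+2}q_r$ and apply the union bound. ∎

### Finite approximations

Let $E$ be an analytic equivalence relation on $2^{\mathbb N}$. Choose a closed set $C\subseteq2^{\mathbb N}\times2^{\mathbb N}\times\mathbb N^{\mathbb N}$ projecting onto $E$. We may take $C$ symmetric in its first two coordinates.

For $s\in\mathbb N^n$, define a graph on $\{0,1\}^n$ by joining $x|n$ to $y|n$ whenever $(x,y,\alpha)\in C$ for some $\alpha$ with $\alpha_i\le s_i$ for all $i\le n$. Let $\operatorname{dist}_s$ be its path distance, with the value $\infty$ allowed.

**Lemma 6.2.** *If $\sup_n\operatorname{dist}_{\sigma|n}(x|n,y|n)<\infty$ for some $\sigma\in\mathbb N^{\mathbb N}$, then $xEy$.*

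*Proof.* For infinitely many $n$, there is a path of the same length $k$ from $x|n$ to $y|n$. If $k=0$, then $x=y$. Otherwise, choose triples $(x^n_t,y^n_t,\alpha^n_t)\in C$, for $1\le t\le k$, witnessing its edges.

The $i$th coordinate of $\alpha^n_t$ is at most $\sigma_i$ once $n\ge i$. By a diagonal argument, all $k$ triples converge along a subsequence. Their limits $(x_t,y_t,\alpha_t)$ lie in $C$ and satisfy $x_1=x$, $y_t=x_{t+1}$ for $t<k$, and $y_k=y$. Transitivity gives $xEy$. ∎

### The reduction

Fix a bijection $r:\mathbb N^2\to\mathbb N$. Let $J$ consist of the triples $j=(m,s,u)$ with $m\in\mathbb N$, $s\in\mathbb N^n$ and $u\in\{0,1\}^n$, for some $n\ge1$.

Choose the weights for $j$ so that (5.2) reads
$$Z_0+\sum_{i=1}^n\frac{Z_{r(m,i)}}{s_i}=d_j.\tag{6.2}$$
Here each $Z_r$ is an $r$-block, and different blocks use disjoint lists of variables. These weights satisfy (5.1). Define a continuous map $c:2^{\mathbb N}\to\mathbb Z^J$ by
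$$c(x)_{(m,s,u)}=\min\{m,\operatorname{dist}_s(x|n,u)\}.$$
We claim that $xEy$ if and only if $d=c(y)-c(x)$ is solvable.

Suppose $(x,y,\alpha)\in C$. Apply Lemma 6.1(1) with $\beta_0=1$ and $\beta_{r(m,i)}=m\alpha_i$ to obtain $\nu$. Fix $j=(m,s,u)$.

- If $\alpha_i\le s_i$ for all $i\le n$, then $x|n$ and $y|n$ are equal or adjacent. So $|d_j|\le1$. Take $Z_0=d_j$ and all other blocks zero.
- Otherwise, choose $i\le n$ with $s_i<\alpha_i$. Since $|d_j|\le m$, we have $|s_id_j|\le\beta_{r(m,i)}$. Take $Z_{r(m,i)}=s_id_j$ and all other blocks zero.

Realizing the blocks independently solves (6.2). So $d$ is solvable.

Conversely, suppose $d$ is solvable with law $\nu$, and take $\beta_r$ from Lemma 6.1(2). The blocks in (6.2) have distinct indices, and $\sum_{r\ge0}2^{-r-2}<1$. With positive probability they all satisfy their bounds. Therefore
$$|d_{(m,s,u)}|\le\beta_0+\sum_{i=1}^n\frac{\beta_{r(m,i)}}{s_i}.$$
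Take $m=\beta_0+2$ and $\sigma_i=2^i\beta_{r(m,i)}$. For $j=(m,\sigma|n,x|n)$ we have $c(x)_j=0$, so
$$\min\{m,\operatorname{dist}_{\sigma|n}(y|n,x|n)\}\le\beta_0+1<m.$$
This holds for every $n$. Lemma 6.2 gives $xEy$, proving the claim.

By Proposition 5.1, the groups $G_x=G(c(x))$ satisfy the first assertion of Theorem A. Every analytic equivalence relation on a standard Borel space reduces to one on $2^{\mathbb N}$. So it remains only to check that measure equivalence and orbit equivalence are analytic.

The finite marked groups form a countable set and are equivalent only to finite groups, so we may ignore them. After taking a product with $[0,1]$, a coupling of infinite groups is isomorphic to $\mathbb R$ with Lebesgue measure. For two groups in $\mathcal G_n$, it is specified by $2n$ elements of the Polish group $\operatorname{Aut}(\mathbb R,\mathrm{Leb})$ and two elements of the Polish space of finite-measure sets modulo null sets.

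The group relations, commutation of the actions, and disjointness and covering by translates are countably many Borel conditions on these data and the two groups. Equality of the fundamental domains is also Borel. Both relations are therefore projections of Borel sets. ∎

## 7. Proof of Theorem B

Again let $K$ be free on $a,b$, and let $P=K\times\langle z\rangle$, with the word metric for $a,b,z$. Put
$$L_n=30(n!)^2,\qquad w_n=\prod_{i=1}^{20}ab^{L_n+i},\qquad\ell_n=|w_n|=20L_n+230.$$
Then $n\ell_n<\ell_{n+1}$ and $n\ell_n/\ell_{n+1}\to0$.

**Lemma 7.1.** *If $(d_n)$ is a sequence of integers with $\sup_n|d_n|/\ell_n<\infty$, there is a Lipschitz function $\varphi:K\to\mathbb Z$ with*
$$\varphi(gw_n)-\varphi(g)=d_n\qquad(g\in K,\ n\ge1).$$

*Proof.* Call the path from $g$ to $gw_n$ in the Cayley tree an *$n$-path*. Put $\lambda_n=2L_n+41$, so that $\lambda_n\le\ell_n/8$.

An $n$-path and a different $m$-path share at most $\min(\lambda_n,\lambda_m)$ edges. Indeed, both words are positive, so the paths traverse their common segment in the same direction. If this segment contained two $a$-edges, it would contain a subword $ab^ka$. The exponent $k$ determines both the word and the position within it, so the paths would coincide. The common segment thus has at most one $a$-edge, which gives the bound.

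For an $n$-path $\gamma$, let $o_\gamma$ be its vertex closest to $1$. Delete from $\gamma$ the edges lying within distance $\lambda_n$ of $o_\gamma$, and call the remaining set of edges $O_\gamma$. Then
$$|O_\gamma|\ge\tfrac34\ell_n,\qquad|\gamma\setminus O_\gamma|\le\tfrac14\ell_n.$$
If $e\in O_\gamma$, then $\gamma$ contains $e$ and the $\lambda_n$ edges preceding it on the geodesic from $1$. By the overlap bound, the sets $O_\gamma$ are pairwise disjoint.

For a bounded real family $\alpha=(\alpha_\gamma)$, let $f_\alpha$ be the function on edges that equals $\alpha_\gamma$ on $O_\gamma$ and vanishes outside these sets. For an $n$-path $\gamma$, put
$$(\Phi\alpha)_\gamma=\frac1{|O_\gamma|}\Bigl(d_n-\sum_{e\in\gamma\setminus O_\gamma}f_\alpha(e)\Bigr).$$
The map $\Phi$ preserves boundedness and is a $\frac13$-contraction in the supremum norm. Its fixed point gives a bounded function $f$ on edges whose sum along every $n$-path is $d_n$.

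Since the Cayley graph is a tree, there is $\varphi_0:K\to\mathbb R$ with $\varphi_0(gs)-\varphi_0(g)=f(\{g,gs\})$ for $s\in\{a,b\}$. It is Lipschitz and has the required increments. These increments are integers, so $\varphi=\lfloor\varphi_0\rfloor$ works. ∎

### The groups

Enumerate the pairs $(j,k)$ with $1\le k\le j$ lexicographically as $(j_n,k_n)$. Then $j_n\le n$. For $x\in\prod_j\{1,\dots,j\}$, put
$$s_n(x)=w_nz^{(x_{j_n}-k_n)\ell_n},\qquad\rho_n(x)=|s_n(x)|=(1+|x_{j_n}-k_n|)\ell_n.$$
Since $\ell_n\le\rho_n(x)\le n\ell_n$, the sequence $\rho_n(x)$ is strictly increasing.

Let $\Gamma_x$ have vertex set $P$ and edges $\{p,ps_n(x)\}$, for $p\in P$ and $n\ge1$. Let $A_x$ be the graph product of infinite cyclic groups $\langle t_p\rangle$ over $\Gamma_x$. The group $P$ acts by left translation. With $t=t_1$, define
$$H_x=A_x\rtimes P=\bigl\langle a,b,z,t\ \big|\ [a,z],\ [b,z],\ [t,s_n(x)ts_n(x)^{-1}]\ (n\ge1)\bigr\rangle.$$
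This group is torsion-free by (F1).

### Bounded differences give bi-Lipschitz equivalence

Suppose $\sup_j|x_j-y_j|<\infty$. Apply Lemma 7.1 with $d_n=(y_{j_n}-x_{j_n})\ell_n$. The map
$$\theta(gz^k)=gz^{k+\varphi(g)}$$
is a bi-Lipschitz bijection of $P$, and $\theta(ps_n(x))=\theta(p)s_n(y)$. So it is a graph isomorphism $\Gamma_x\to\Gamma_y$ and induces an isomorphism $\theta_*:A_x\to A_y$.

Define a bijection $\Psi:H_x\to H_y$ by $\Psi(up)=\theta_*(u)\theta(p)$, for $u\in A_x$ and $p\in P$. Since $upt=ut_pp$, we have $\Psi(ht)=\Psi(h)t$. The endpoints of an edge labelled $a$, $b$ or $z$ have images a uniformly bounded distance apart, because $\theta$ is Lipschitz. The same statements hold for $\Psi^{-1}$. Thus $\Psi$ is bi-Lipschitz, and in particular a quasi-isometry.

### Quasi-isometry forces bounded differences

Say that a marked group *has the gap $(r,R)$* if every relation of length at most $R$ is a consequence of relations of length at most $r$. Equivalently, every loop of length at most $R$ in the Cayley graph becomes null-homotopic after all loops of length at most $r$ are filled. The following is Bowditch's argument [B].

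**Lemma 7.2.** *If $H$ and $H'$ are quasi-isometric, there is $\kappa\in\mathbb N$ such that, for all $r,R\ge1$, the gap $(r,\kappa R)$ in $H'$ implies the gap $(\kappa r,R)$ in $H$.*

*Proof.* Choose $k\in\mathbb N$ and maps $f:H\to H'$ and $g:H'\to H$ that extend to send edges to paths of length at most $k$, with $gf$ within distance $k$ of the identity on vertices. Put $\kappa=(k+1)^2$.

Let $\gamma$ be a loop of length at most $R$ in $H$. By hypothesis, $f\gamma$ can be filled using loops of length at most $r$. So $gf\gamma$ can be filled using loops of length at most $kr$. The loops $\gamma$ and $gf\gamma$ bound an annulus of loops of length at most $k^2+2k+1=\kappa$. ∎

**Lemma 7.3.** *For $n\ge2$, the group $H_x$ has the gap $(4\rho_{n-1}(x)+4,\ \rho_n(x)-1)$. It does not have the gap $(\rho_n(x)-1,\ 4\rho_n(x)+4)$.*

*Proof.* Define $H_x^{(n)}$ like $H_x$, using only the elements $s_i(x)$ with $i<n$. Its defining relators have length at most $4\rho_{n-1}(x)+4$.

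Consider a relation of $H_x$ of length less than $\rho_n(x)$. Using only the relations of $P$, rewrite it as a product of elements $t_p^{\pm1}$, where each $p$ is the image in $P$ of a prefix. These vertices have pairwise distances less than $\rho_n(x)$ in $P$. So no edge of index $i\ge n$ joins two of them. The two graphs therefore induce the same subgraph on these vertices, and the relation already holds in $H_x^{(n)}$. This proves the first assertion.

In the graph defining $H_x^{(n)}$, the vertices $1$ and $s_n(x)$ are distinct and nonadjacent. Their vertex groups generate a free group of rank two. So the relator $[t,s_n(x)ts_n(x)^{-1}]$, of length $4\rho_n(x)+4$, is nontrivial in $H_x^{(n)}$. It is therefore not a consequence of relations of length less than $\rho_n(x)$. ∎

This proof also shows that the relations of length less than $\ell_n$ depend only on $s_1(x),\dots,s_{n-1}(x)$. Hence $x\mapsto H_x$ is continuous.

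Now suppose $H_x$ and $H_y$ are quasi-isometric, and take $\kappa$ from Lemma 7.2 with $H=H_x$ and $H'=H_y$. For all sufficiently large $n$,
$$\kappa(4\rho_{n-1}(y)+4)\le\ell_n-1\le\rho_n(x)-1.$$
Suppose $\rho_n(y)>\kappa(4\rho_n(x)+4)$ for such an $n$. The first assertion of Lemma 7.3 for $H_y$, together with Lemma 7.2, would give $H_x$ the gap $(\rho_n(x)-1,\ 4\rho_n(x)+4)$. This contradicts the second assertion. Thus
$$\rho_n(y)\le8\kappa\,\rho_n(x)$$
for all sufficiently large $n$.

Given $j$, choose $n$ with $(j_n,k_n)=(j,x_j)$. Then $n\ge j$, $\rho_n(x)=\ell_n$ and $\rho_n(y)=(1+|y_j-x_j|)\ell_n$. So $|y_j-x_j|\le8\kappa$ for all sufficiently large $j$. This proves Theorem B. ∎

## References

[AM] Y. Antolín and A. Minasyan, *Tits alternatives for graph products*, J. Reine Angew. Math. 704 (2015), 55–83.

[AS] S. Adams and R. Spatzier, *Kazhdan groups, cocycles and trees*, Amer. J. Math. 112 (1990), 271–287.

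[B] B. Bowditch, *Continuously many quasiisometry classes of 2-generator groups*, Comment. Math. Helv. 73 (1998), 232–236.

[EH] A. Escalier and C. Horbez, *Graph products and measure equivalence: classification, rigidity, and quantitative aspects*, arXiv:2401.04635.

[F] A. Furman, *Gromov's measure equivalence and rigidity of higher rank lattices*, Ann. of Math. 150 (1999), 1059–1081.

[FS] R. Frigerio and A. Sisto, *Central extensions and bounded cohomology*, Ann. H. Lebesgue 6 (2023), 225–258.

[Ge] S. Gersten, *Bounded cocycles and combings of groups*, Internat. J. Algebra Comput. 2 (1992), 307–326.

[Gr] E. Green, *Graph products of groups*, Ph.D. thesis, University of Leeds, 1990.

[IT] A. Ioana and R. Tucker-Drob, *A continuum of non-measure equivalent groups*, arXiv:2512.04531.

[K] Y. Kida, *Measure equivalence rigidity of the mapping class group*, Ann. of Math. 171 (2010), 1851–1901.

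[KLS] R. Kropholler, I. Leary and I. Soroko, *Uncountably many quasi-isometry classes of groups of type FP*, arXiv:1712.05826.

[LR] A. Louveau and C. Rosendal, *Complete analytic equivalence relations*, Trans. Amer. Math. Soc. 357 (2005), 4839–4866.

[MOW] A. Minasyan, D. Osin and S. Witzel, *Quasi-isometric diversity of marked groups*, arXiv:1911.01137.

[PRWW] G. Puccetti, P. Rigo, B. Wang and R. Wang, *Centers of probability measures without the mean*, J. Theoret. Probab. 32 (2019), 1482–1501.

[R] C. Rosendal, *Cofinal families of Borel equivalence relations and quasiorders*, J. Symbolic Logic 70 (2005), 1325–1340.

[S] G. Simons, *An unexpected expectation*, Ann. Probab. 5 (1977), 157–158.

[T1] S. Thomas, *On the complexity of the quasi-isometry and virtual isomorphism problems for finitely generated groups*, Groups Geom. Dyn. 2 (2008), 281–307.

[T2] S. Thomas, *The complexity of the quasi-isometry relation for finitely generated groups*, lecture slides, 49th Cornell Topology Festival, 2011.

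[TV] S. Thomas and B. Velickovic, *On the complexity of the isomorphism relation for finitely generated groups*, J. Algebra 217 (1999), 352–373.

[Z] R. Zimmer, *Strong rigidity for ergodic actions of semisimple Lie groups*, Ann. of Math. 112 (1980), 511–529.
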